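\documentclass[oneside,a4paper,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{Theox}{Theorem}
\renewcommand{\theTheox}{\Alph{Theox}}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\tW}{\widetilde{W}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\HH}{HH}
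\DeclareMathOperator{\ld}{ld}

\title{The isomorphism problem for affine Hecke algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Complex affine Hecke algebras, with arbitrary root data and arbitrary
parameters different from $-1$, are classified up to isomorphism. The tool is
the determinant that measures the difference between such an algebra and the
double centraliser of its lowest cell module. Its divisor is shown to be a
derived invariant from which the root datum can be recovered. Derived
equivalent affine Hecke algebras turn out to be isomorphic, under a restriction
on unequal parameters in type $G_2$. This answers Iwahori's question for all
root data, proves a conjecture of Aubert, Baum, Plymen and Solleveld on Morita
equivalence, and shows that for $n\geq 3$ the category of smooth
representations of $GL_n$ over a non-archimedean local field remembers
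precisely the size of the residue field.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

This article decides when two affine Hecke algebras are isomorphic, and it
compares the answer with Morita equivalence and with derived equivalence. All
algebras, isomorphisms and equivalences are over $\CC$.

By Tits' deformation theorem, a semisimple Hecke algebra of a finite Weyl group
is isomorphic to the group algebra. Iwahori asked whether an affine Hecke
algebra $H_q$ is likewise isomorphic to the group algebra $H_1$ of the extended
affine Weyl group, see \cite{SX}. The usual invariants do not help. Lusztig's
asymptotic algebra matches the simple modules for almost all values of $q$, and
Baum and Nistor \cite{BN} used it to match periodic cyclic homology. Moreover,
in type $\widetilde A_1$ the algebras are isomorphic for all $q\neq-1$.

In type $\widetilde A_2$, however, Xi \cite{Xi} showed that the answer is
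negative, and Yan \cite{Yan} proved that $H_q\cong H_{q'}$ only for
$q'=q^{\pm1}$. Shoji and Xi \cite{SX} proved $H_q\not\cong H_1$ for $q\neq1$
when there is no component of type $A_1$, leaving aside some roots of unity in
type $E_8$. Aubert, Baum, Plymen and Solleveld \cite[Theorem 9.2]{ABPS} used
the algebras of $SL_3$ to show that their stratified equivalence between $H_q$
and $H_1$ cannot be improved to a Morita equivalence. They conjectured the same
for every root system containing non-perpendicular roots. We are not aware of a
classification beyond these cases, even for equal parameters.
\medskip

To state the results, let $\cR$ be a root datum with lattice $X$ and Weyl group
$W$. Write $\tW=X\rtimes W=W_a\rtimes\Omega$, where $(W_a,S)$ is the affine
Coxeter system and $\Omega$ consists of the elements of length zero. A
parameter function $q:S\to\CC^\times$ is constant on $\tW$-conjugacy classes,
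and $H(\cR,q)$ is the Hecke algebra of $\tW$ with quadratic relations
$(T_s+1)(T_s-q_s)=0$. We assume that no root lies in $2X$. This loses no
algebras, as explained in Section \ref{sec:det}. For $q_s\neq-1$ put
\[
\xi_s=\frac{q_s-1}{q_s+1}.
\]
Call $(\cR,q)$ and $(\cR',q')$ \emph{similar} if $(\tW,S,\Omega)$ can be
identified with $(\tW',S',\Omega')$ in such a way that, after replacing $q'$ by
its inverse on some conjugacy classes,
\begin{enumerate}
\item[(S1)] $q_s=q'_s$ whenever $s$ lies on an edge of the Coxeter graph with
  label $3$ or $6$;
\item[(S2)] $\xi_s\xi_t=\xi'_s\xi'_t$ whenever $s$ and $t$ are joined by an
  edge with label $4$.
\end{enumerate}

\begin{Theox}[Theorem \ref{thm:main}]\label{A}
Suppose that no parameter equals $-1$. Then $H(\cR,q)$ and $H(\cR',q')$ are
isomorphic if and only if $(\cR,q)$ and $(\cR',q')$ are similar.
\end{Theox}

Passing to module categories or to derived categories loses almost nothing.

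\begin{Theox}[Theorem \ref{thm:main}]\label{B}
Suppose that no parameter equals $-1$ and that $H(\cR,q)$ and $H(\cR',q')$ are
derived equivalent. Then $\cR\cong\cR'$. Moreover the two algebras are
isomorphic if there is no component of type $G_2$, or if one of the following
holds on each component of type $G_2$:
\begin{enumerate}
\item[(G1)] both $q$ and $q'$ are real and positive;
\item[(G2)] both $q$ and $q'$ are constant;
\item[(G3)] one of $q$ and $q'$ is identically $1$.
\end{enumerate}
\end{Theox}

For the remaining parameters in type $G_2$ we only show that a derived
equivalence class contains at most six isomorphism classes, see Remark
\ref{rem:G2}. For equal parameters no restriction is needed, and the value $-1$
is allowed. Yan's rule $q'=q^{\pm1}$ has exactly one exception.

\begin{Theox}[Theorem \ref{thm:equal}]\label{C}
Let $\cR$ be any root datum with a component of rank at least two, and let
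$q,q'\in\CC^\times$. The equal parameter algebras $H_q$ and $H_{q'}$ are
derived equivalent if and only if they are isomorphic. This happens precisely
when $q'=q^{\pm1}$, or when all components have type $A_1$ or $B_2$,
$q,q'\neq-1$ and $\xi'^2=-\xi^2$.
\end{Theox}

In particular, $H_q$ is Morita equivalent to $H_1$ only for $q=1$, which proves
the conjecture from \cite{ABPS}. Corollary \ref{cor:Iwahori} answers Iwahori's
question for arbitrary parameters.

Karemaker \cite{Kar} observed that the category of smooth representations of
$GL_2$ over a $p$-adic field does not depend on the field. For larger $n$ it
does.

\begin{Theox}[Theorem \ref{thm:padic}]\label{D}
Let $n\geq3$ and let $F$ and $F'$ be non-archimedean local fields. The
categories of smooth complex representations of $GL_n(F)$ and of $GL_n(F')$ are
equivalent if and only if the residue fields of $F$ and $F'$ have the same
cardinality.
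\end{Theox}

Our first step resembles a construction of Carvalho, Koenig and Lomp \cite{CKL}. They
embed an affine cellular algebra \cite{KX} into the double centraliser of its
cell modules, which is its asymptotic algebra, and they control the embedding
by the determinants of the swich matrices. For an affine Hecke algebra the
lowest cell module is already faithful. In Section \ref{sec:det} we use the
resulting embedding to show that the divisor of the swich determinant is a
derived invariant. Discriminants have been applied to isomorphism problems
before, notably by Ceken, Palmieri, Wang and Zhang \cite{CPWZ}.

The difficulty is that the centre is often a polynomial ring and so has very
many automorphisms. In Section \ref{sec:val} we show that the determinant
singles out the monomial valuations of the centre, as the zeros of the log
discrepancy of a pluricanonical form. This way of attaching a set of valuations
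to a form goes back to Kontsevich and Soibelman \cite{KS}, see also \cite{GHK}.
In Section \ref{sec:centre} these valuations give the root datum and reduce the
problem to rank two, which is treated in Section \ref{sec:rank2}. The final
section contains an example and the applications.

\section{The determinant of an affine Hecke algebra}\label{sec:det}

In this section we recall the Bernstein presentation, define a central element
$f$ and prove that its divisor is a derived invariant.

Let $\cR=(X,R,Y,R^\vee,\Pi)$ be a reduced based root datum, with root lattice
$Q$. Let $A=\CC[X]$, with basis $\theta_x$ $(x\in X)$, and put $Z=A^W$ and
$T=\Spec A$. The fields of fractions of $Z$ and $A$ are denoted by
$K\subset L$.

A root $\alpha$ is \emph{special} if $\alpha^\vee\in2Y$. We put
$\varepsilon_\alpha=2$ in this case and $\varepsilon_\alpha=1$ otherwise.
Special roots are short roots of components of type $B_n$, $n\geq1$. The
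corresponding component of the Coxeter graph has type $\widetilde C_n$ (or
$\widetilde A_1$), and $\Omega$ fixes it pointwise. For $\alpha\in\Pi$ let
$q_\alpha=q_{s_\alpha}$. If $\alpha$ is special, let $q^*_\alpha$ be the value
of $q$ at the other end of this graph, and otherwise let $q^*_\alpha=q_\alpha$.
Extend both to $W$-invariant functions on $R$ and fix $W$-invariant square
roots, the same for $q_\alpha$ and $q_\alpha^*$ when $\alpha$ is not special.
Put
\[
u_\alpha=q_\alpha^{1/2}q_\alpha^{*\,1/2},\qquad
v_\alpha=q_\alpha^{1/2}q_\alpha^{*\,-1/2},\qquad
G_\alpha=\frac{(u_\alpha\theta_\alpha-1)(v_\alpha\theta_\alpha+1)}
{\theta_{2\alpha}-1}=\frac{N_\alpha}{D_\alpha},
\]
where $D_\alpha=\theta_{\varepsilon_\alpha\alpha}-1$ and $N_\alpha\in A$. Note
that $D_\alpha$ is a reduced equation of the fixed locus of $s_\alpha$ on $T$.

By \cite[\S3]{Lus}, the algebra $H=H(\cR,q)$ is, as a vector space, the tensor
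product of $A$ and the Hecke algebra $H_W$ of $W$. Both are subalgebras, and
\begin{equation}\label{eq:bernstein}
(T_s+1)g-s(g)(T_s+1)=G_\alpha\,(g-s(g))
\qquad(g\in A,\ s=s_\alpha,\ \alpha\in\Pi).
\end{equation}
Suppose that some roots lie in $2X$. Replace each such root $\alpha$ by
$\alpha/2$ and its coroot by $2\alpha^\vee$, and give the new root the
parameters $q_{\alpha/2}=q_\alpha$ and $q^*_{\alpha/2}=1$. This changes neither
$\tW$ nor \eqref{eq:bernstein}. So we assume from now on that all roots are
primitive in $X$.

Write $x_\alpha=\theta_\alpha+\theta_{-\alpha}$,
$a_\alpha=u_\alpha+u_\alpha^{-1}$ and $b_\alpha=-v_\alpha-v_\alpha^{-1}$.

\begin{definition}
Put $f_\alpha=(x_\alpha-a_\alpha)(x_\alpha-b_\alpha)$ and
$\delta_\alpha=x_\alpha^2-4$ if $\alpha$ is special, and
$f_\alpha=x_\alpha-a_\alpha$ and $\delta_\alpha=x_\alpha-2$ otherwise. The
\emph{determinant} of $H$ is $f=\prod_{\alpha>0}f_\alpha\in Z$. We also put
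$\delta=\prod_{\alpha>0}\delta_\alpha\in Z$.
\end{definition}

For all roots, special or not,
\begin{equation}\label{eq:ratio}
N_\alpha N_{-\alpha}=-q_\alpha f_\alpha,\qquad
D_\alpha D_{-\alpha}=-\delta_\alpha,\qquad
\frac{\delta_\alpha}{f_\alpha}
=\frac{x_\alpha^2-4}{(x_\alpha-a_\alpha)(x_\alpha-b_\alpha)},
\end{equation}
and
\begin{equation}\label{eq:a-b}
a_\alpha-b_\alpha=(q_\alpha^{1/2}+q_\alpha^{-1/2})
(q_\alpha^{*\,1/2}+q_\alpha^{*\,-1/2}).
\end{equation}

Let $\Delta$ be the $H$-module induced from the sign character of $H_W$. It can
be identified with $A$, and then $T_{s_\alpha}+1$ acts as
$G_\alpha(1-s_\alpha)$.

\begin{lemma}\label{lem:embed}
The action on $\Delta$ is an embedding $H\to\End_Z(\Delta)$, which becomes an
isomorphism over $K$. The centre of $H$ is $Z$.
\end{lemma}

\begin{proof}
By \eqref{eq:bernstein}, $Z$ is central. The algebra $\End_K(L)$ has $L$-basis
$W$, and the images of the $T_w$ $(w\in W)$ are triangular with respect to this
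basis, with non-zero diagonal entries. This proves the first statement. It
follows that the centre is $K\cap H=Z$.
\end{proof}

\begin{remark}
The name of $f$ has the following origin. When $X$ is the weight lattice, $A$
is free over $Z$, the module $\Delta$ is the cell module of the lowest cell,
and $\End_Z(\Delta)$ is the corresponding factor of the asymptotic algebra in
the sense of \cite{CKL}. The swich matrix is the Gram matrix of a form
$(g,h)\mapsto\operatorname{Tr}_{L/K}(gh\prod_\alpha G_\alpha)$, where $\alpha$
runs over a positive system. By \eqref{eq:ratio} its determinant is a non-zero
multiple of $f^{|W|/2}$. We will not need freeness, or a cell chain.
\end{remark}

The embedding allows us to compute $\HH_0(H)=H/[H,H]$ in codimension one. The
passage to rank one in the next proof follows Lusztig's first reduction theorem
\cite[\S8]{Lus}.

\begin{proposition}\label{prop:length}
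Let $\fp$ be a prime ideal of $Z$ of height one. The torsion submodule of the
$Z_\fp$-module $\HH_0(H)_\fp$ has length $\ord_\fp(f)$.
\end{proposition}

\begin{proof}
We may assume $R\neq\emptyset$. Let $\cO$ be a strict henselisation of $Z_\fp$,
and put $B=A\otimes_Z\cO$ and $\Lambda=H\otimes_Z\cO\subset\End_\cO(B)$. It is
enough to compute the torsion of $\HH_0(\Lambda)$. The ring $B$ is a product of
discrete valuation rings, permuted transitively by $W$. The stabiliser of a
factor is the inertia group of the corresponding prime $\fP$ of $A$.

Since $\fP$ has height one, there is at most one pair of roots $\pm\beta$ with
$f_\beta\delta_\beta\in\fP$. We choose the factor so that $\beta$ is simple. If
there is no such pair, let $\beta$ be any simple root. A non-trivial element of
$W$ fixing a divisor pointwise is a reflection. So the inertia group is
$\langle s_\beta\rangle$ if $D_\beta\in\fP$, and trivial otherwise. Let
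$e\in B$ be the sum of the idempotents of the one or two factors in the
$s_\beta$-orbit of the chosen factor. Then $N_\gamma e$ and $D_\gamma e$ are
units of $Be$ for all roots $\gamma\neq\pm\beta$.

Put $W^+=\{w\in W: w\beta>0\}$. The idempotents $wew^{-1}$ with $w\in W^+$ are
orthogonal and have sum $1$. Let $w\in W^+$, $\alpha\in\Pi$ and
$\gamma=w^{-1}\alpha$. Then
\begin{equation}\label{eq:move}
(T_{s_\alpha}+1)\,we=w\,G_\gamma e-s_\alpha w\,G_{-\gamma}e.
\end{equation}
If $\gamma\neq\beta$, then $s_\alpha w\in W^+$ and $G_{\pm\gamma}e$ are units.
By induction on the length, it follows that $we\in\Lambda$ for all $w\in W^+$.
In the same way $ew^{-1}\in\Lambda$. Hence $\Lambda$ is a matrix ring over
$e\Lambda e$, with matrix units $w_1ew_2^{-1}$. The ring $e\Lambda e$ is
generated by the matrix entries of the generators of $\Lambda$. By
\eqref{eq:move}, it is therefore generated by $Be$ and $G_\beta(1-s_\beta)e$.

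Write $Be=\cO\oplus\cO\pi$ with $s_\beta(\pi)=-\pi$. Then $\pi$ generates the
same ideal as $D_\beta e$, and $\pi^2$ is a unit or a uniformiser of $\cO$.

Suppose $G_\beta e\notin Be$. Then $Be$ is a ramified discrete valuation ring
and $N_\beta e$ is a unit, so $\ord_\fp(f)=0$. The ring $e\Lambda e$ is
generated by $Be$ and $\pi^{-1}(1-s_\beta)$. So it equals $\End_\cO(Be)$, and
there is no torsion.

Suppose $G_\beta e\in Be$ and put $\sigma=G_\beta s_\beta e$. Then
$e\Lambda e$ has $\cO$-basis $1,\pi,\sigma,\pi\sigma$, with
$\sigma\pi=-\pi\sigma$ and $\sigma^2=q_\beta f_\beta/\delta_\beta\in\cO$. Its
commutators span
$\cO\,\pi\sigma\oplus\cO\,\pi^2\sigma\oplus\cO\,\sigma^2\pi$. So the torsion
has length $\ord(\pi^2\sigma^2)=\ord_\fp(f)$.
\end{proof}

Objects attached to a second algebra $H'=H(\cR',q')$ will carry a dash.

\begin{definition}
An algebra isomorphism $\varphi:Z\to Z'$ is \emph{admissible} if $\varphi(f)$
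and $f'$ generate the same ideal.
\end{definition}

\begin{corollary}\label{cor:invariant}
An isomorphism or a derived equivalence between $H$ and $H'$ gives an
admissible isomorphism $Z\to Z'$. If moreover no parameter of $H$ equals $-1$,
then no parameter of $H'$ does.
\end{corollary}

\begin{proof}
Derived equivalent algebras are related by a two-sided tilting complex
\cite{Ric}. It induces isomorphisms of Hochschild cohomology and homology which
respect the cap product \cite{AK}. In degree zero these are an isomorphism
$\varphi:Z\to Z'$ and a $\varphi$-semilinear isomorphism
$\HH_0(H)\to\HH_0(H')$. As $Z$ is normal, Proposition \ref{prop:length} shows
that $\varphi$ is admissible.

The divisor of $f$ on $\Spec Z$ has a multiple component exactly when
$a_\alpha=b_\alpha$ for some root $\alpha$. (If $\alpha$ is not special, then
$b_\alpha=-2$. The double zero of $x_\alpha-2$ lies on the ramification locus,
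while that of $x_\alpha+2$ does not.) By \eqref{eq:a-b}, this means that some
parameter is $-1$.
\end{proof}

\section{Valuations attached to the determinant}\label{sec:val}

The goal of this section is to characterise the monomial valuations of $Z$ in
terms of the ideal $(f)$. \emph{In Sections \ref{sec:val}--\ref{sec:rank2}, no
parameter equals $-1$.}

Let $dt$ be a translation invariant volume form on $T$. The rational
bicanonical form
\[
\omega=\frac{\delta}{f}\;dt^{\otimes2}
\]
is $W$-invariant, so it is also a form on $\Spec Z$. The quotient map has
ramification index two along the components of $\delta=0$, where $\delta$
vanishes to order two. Therefore
\begin{equation}\label{eq:div}
\dv(\omega)=-\dv(f)\qquad\text{on }\Spec Z.
\end{equation}

A \emph{divisorial valuation} of $K$ or $L$ is one of the form $v=c\ord_E$,
where $c\in\QQ_{>0}$ and $E$ is a prime divisor on a normal model of the field.
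Its \emph{log discrepancy} is
\[
\ld(v)=c\,\bigl(1+\tfrac12\ord_E(\omega)\bigr).
\]
We use two standard facts, see \cite[Chapter 2]{Kol} and \cite[\S5]{JM}.
\begin{enumerate}
\item[(V1)] In a finite field extension, divisorial valuations restrict and
  extend to divisorial valuations, and $\ld$ is preserved.
\item[(V2)] Suppose $v$ has a centre on a smooth model on which
  $-\frac12\dv(\omega)$ has simple normal crossings and coefficients at most
  $1$. Then $\ld(v)\geq0$. Equality holds only if $v$ is monomial in local
  equations of components with coefficient $1$.
\end{enumerate}
We also need the connectedness theorem of Birkar \cite[Theorem 1.2]{Bir} and of
Filipazzi and Svaldi \cite[Theorem 1.1]{FS}, in the following special case.
\begin{enumerate}
\item[(V3)] Let $M$ be a normal projective variety and $B$ an effective
  $\QQ$-divisor with $K_M+B\sim_\QQ0$. Consider the centres on $M$ of the
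  divisorial valuations with log discrepancy $\leq0$ for $(M,B)$. If their
  union is disconnected, then there are exactly two such centres.
\end{enumerate}
For $B=-\frac12\dv(\omega)$, the log discrepancy in (V3) is $\ld$.

For $0\neq y\in Y_\QQ$, the \emph{monomial valuation} $v_y$ of $L$ is given by
$v_y(\sum g_x\theta_x)=\min\{\langle x,y\rangle:g_x\neq0\}$.

\begin{theorem}\label{thm:skeleton}
Every divisorial valuation $v$ of $L$ satisfies $\ld(v)\geq0$. Equality holds
if and only if $v$ is monomial.
\end{theorem}

\begin{proof}
The form $dt$ has simple poles along toric divisors, and
$v_y(\delta_\alpha/f_\alpha)=0$. So $\ld(v_y)=0$. For the rest we use induction
on the rank of $R$.

\emph{Step 1. Let $R$ be irreducible and $X=Q$. Then $\ld(v)>0$ if $v$ has a
centre on $T$.} In rank one, $f/\delta$ has only simple zeros, by
\eqref{eq:ratio} and \eqref{eq:a-b}, and the claim follows. Let the rank be at
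least two. For $t\in T$ let $R_t$ be the set of roots in the linear span of
those $\alpha$ with $(f_\alpha\delta_\alpha)(t)=0$. Near $t$, the form $\omega$
differs by a unit from the form attached to $(X,R_t)$. By induction, $\ld(v)>0$
as soon as the centre of $v$ contains a point $t$ with $R_t\neq R$. Only
finitely many points satisfy $R_t=R$.

Let $\overline T$ be the projective toric variety of the fan of Weyl chambers,
let $M=\overline T/W$, and let $B=-\frac12\dv(\omega)$ on $M$. The complement
of $\Spec Z$ in $M$ has one irreducible component for each simple root, and
each of them has coefficient $1$ in $B$. By \eqref{eq:div}, $B$ is effective.
The union considered in (V3) consists of these components and of a finite
subset of $\Spec Z$. If this subset were not empty, the union would be
disconnected and there would be at least three centres. So it is empty.

\emph{Step 2. The general case.} Define $y\in Y_\QQ$ by
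$\langle x,y\rangle=v(\theta_x)$, and let $R_y$ be the set of roots orthogonal
to $y$. For $\alpha\notin R_y$ we have $v(\delta_\alpha/f_\alpha)=0$. So
$\ld(v)$ does not change when $R$ is replaced by $R_y$. By induction we may
assume $R_y=R$.

By \eqref{eq:ratio}, $\omega$ is a multiple of the pull-back of the form
attached to the sublattice $Q\oplus X^W$, which has finite index. The Galois
group of this covering acts by translations and so fixes monomial valuations.
Hence $v$ is monomial if and only if its restriction is, and by (V1) we may
assume $X=Q\oplus X^W$.

Now $T=T_1\times\dots\times T_k\times T_0$, with one factor $T_i$ for each
irreducible component of $R$ and with $T_0=\Spec\CC[X^W]$, and $\omega$ is a
product of forms $\omega_i$. For $i\geq1$ let $M_i\to T_i$ be a log resolution
of $\dv(\omega_i)$. By Step 1, all coefficients of $-\frac12\dv(\omega_i)$ on
$M_i$ are less than $1$. Let $M_0$ be a smooth toric compactification of $T_0$.
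As $v(\theta_\alpha)=0$ for all roots, $v$ has a centre on
$M_1\times\dots\times M_k\times M_0$. There $-\frac12\dv(\omega)$ has simple
normal crossings, and its components with coefficient $1$ are those coming from
the boundary of $M_0$. Now (V2) finishes the proof. This argument also covers
the initial case $R=\emptyset$.
\end{proof}

\begin{remark}
The function $\delta/f$ is the Plancherel density of the principal series, and
Step 1 bounds the orders of its poles. For positive parameters a sharper bound
is known, which goes back to Heckman and Opdam \cite{HO}. The argument above
also applies at roots of unity.
\end{remark}

\section{Isomorphisms between centres}\label{sec:centre}

In this section we recover the root datum from the pair $(Z,(f))$. Then we show
that admissible isomorphisms can be restricted to parabolic subsystems and to
root lattices.

Let $X^+$ be the set of dominant weights. The orbit sums
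$m_\lambda=\sum_{x\in W\lambda}\theta_x$ with $\lambda\in X^+$ form a basis of
$Z$. Write $\mu\prec\lambda$ if $0\neq\lambda-\mu\in\QQ_{\geq0}\Pi$.

\begin{lemma}\label{lem:form}
If $\varphi:Z\to Z'$ is admissible, then $\varphi(\omega)\in\CC^\times\omega'$.
\end{lemma}

\begin{proof}
By \eqref{eq:div}, $\varphi(\omega)/\omega'$ is a unit of $Z'$, hence a
multiple of some $\theta_x$. The log discrepancy of $v_y$ with respect to
$\varphi(\omega)$ is $\frac12\langle x,y\rangle$. By Theorem \ref{thm:skeleton}
this is non-negative for all $y\in Y'_\QQ$. So $x=0$.
\end{proof}

\begin{proposition}\label{prop:datum}
Let $\varphi:Z\to Z'$ be admissible. Then $\cR$ can be identified with $\cR'$,
as a based root datum, in such a way that
\begin{equation}\label{eq:tri}
\varphi(m_\lambda)\in c(\lambda)m_\lambda+\sum_{\mu\prec\lambda}\CC m_\mu
\qquad(\lambda\in X^+)
\end{equation}
for a character $c:X\to\CC^\times$.
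\end{proposition}

\begin{proof}
Let $C\subset Y_\QQ$ be the closed dominant chamber. For
$0\neq g=\sum g_\lambda m_\lambda\in Z$ and $y\in C$ put
\[
\deg_y(g)=\max\{\langle\lambda,y\rangle:g_\lambda\neq0\}.
\]
For $y\neq0$ this is $-v_{-y}(g)$. By Theorem \ref{thm:skeleton} and (V1), the
functions $-\deg_y$ with $y\neq0$ are precisely the divisorial valuations of
$K$ with log discrepancy zero, and they are pairwise distinct. So Lemma
\ref{lem:form} gives a bijection $\psi:C\to C'$ with
$\deg_{\psi(y)}(\varphi(g))=\deg_y(g)$.

The functions $y\mapsto\deg_y(g)$ on $C$ are the maxima of finitely many linear
functions $\lambda\in X^+$. Composition with $\psi$ matches them with the
corresponding functions on $C'$, and it respects sums and maxima. Among these
functions, the linear ones are those which are not a maximum of finitely many
others. Hence we obtain an isomorphism of monoids $X^+\to X'^+$. It extends to
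an isomorphism $\gamma:X\to X'$ with
$\langle\gamma x,\psi(y)\rangle=\langle x,y\rangle$.

Thus $\gamma$ preserves the dominant cones, and it maps the dual cone
$\QQ_{\geq0}\Pi$ of $C$ onto $\QQ_{\geq0}\Pi'$. The simple roots are the
primitive vectors on the extremal rays of this cone, so $\gamma(\Pi)=\Pi'$. Up
to positive scalars, the simple coroots are the inequalities defining the
facets of the dominant cone. Exactly one of them is positive on a given
$\alpha\in\Pi$, and it is normalised by $\langle\alpha,\alpha^\vee\rangle=2$.
So $\gamma$ is an isomorphism of based root data.

After this identification, $\deg_y(\varphi(m_\lambda))=\langle\lambda,y\rangle$
for all $y\in C$. This is \eqref{eq:tri}, with $c(\lambda)\neq0$. The function
$c$ is multiplicative, because $m_\lambda m_\mu$ has leading term
$m_{\lambda+\mu}$.
\end{proof}

\begin{definition}
Let $q$ and $q'$ be parameter functions for the same root datum. An admissible
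isomorphism satisfying \eqref{eq:tri} is called \emph{triangular}, with
\emph{symbol} $c$.
\end{definition}

A triangular isomorphism preserves each $\deg_y$. Since $f$ and $f'$ have the
same leading term, it maps $f$ to a scalar multiple of $f'$. We will use
repeatedly that the only dominant weight in $-\QQ_{\geq0}\Pi$ is zero.

\begin{lemma}\label{lem:restrict}
Let $\varphi$ be a triangular isomorphism for $(X,R)$.
\begin{enumerate}
\item For $P\subset\Pi$, it induces a triangular isomorphism for $(X,R_P)$,
  where $R_P$ is the subsystem spanned by $P$.
\item It restricts to a triangular isomorphism for $(Q,R)$.
\end{enumerate}
In both cases the numbers $q_\alpha$ and $q^*_\alpha$ are kept, on either side.
\end{lemma}

\begin{proof}
(1) Choose $y\in C$ orthogonal to $P$ and to no other simple root. Taking the
terms of highest $y$-degree identifies the graded ring of $Z$ for $\deg_y$ with
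the span of the $W_P$-orbit sums $m^P_\lambda$, $\lambda\in X^+$. On this ring
$\varphi$ induces an automorphism $\varphi_P$. It sends $m^P_\lambda$ to
$c(\lambda)m^P_\lambda$ plus terms $m^P_\mu$ with
$0\neq\lambda-\mu\in\QQ_{\geq0}P$. If $\lambda$ is fixed by $W_P$, there are no
such terms, so $\varphi_P(\theta_\lambda)=c(\lambda)\theta_\lambda$. Inverting
these $\theta_\lambda$, we extend $\varphi_P$ to $A^{W_P}$. The terms of
highest degree of $f$ and $f'$ are the determinants for $R_P$, multiplied by a
$W_P$-invariant monomial. Hence $\varphi_P$ is admissible.

(2) First let $q=q'$ and $c=1$. We claim that $\varphi$ is the identity. It
fixes $f$, and it is locally unipotent by \eqref{eq:tri}. So $\log\varphi$ is a
locally nilpotent derivation, whose kernel $Z_0$ contains $f$. Suppose that it
is not zero. Then $Z[h^{-1}]=Z_0[h^{-1}][z]$ is a polynomial ring, for some
$z\in Z$ and $0\neq h\in Z_0$. Let $K_0$ be the field of fractions of $Z_0$,
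and write $\omega=g\,(dz\wedge\nu)^{\otimes2}$ with a form $\nu$ of top degree
on $K_0$. By \eqref{eq:div}, $g$ has no zeros or poles on $\Spec K_0[z]$, so
$g\in K_0$. Then $\omega$ has a pole of order four at $z=\infty$. This gives a
valuation with log discrepancy $-1$, contrary to Theorem \ref{thm:skeleton}.

In general, each $\zeta\in\Hom(X/Q,\CC^\times)$ acts on $Z$ by
$\theta_x\mapsto\zeta(x)\theta_x$, and fixes $f$ and $f'$. The commutator
$\varphi^{-1}\zeta^{-1}\varphi\zeta$ has symbol $1$ and preserves $(f)$, so it
is the identity. Hence $\varphi$ preserves the grading by $X/Q$. In particular
it preserves $\CC[Q]^W$ and $\CC[Q\oplus X^W]^W$. By \eqref{eq:ratio} and Lemma
\ref{lem:form}, its restriction to the latter ring matches the two forms up to
a scalar. By \eqref{eq:div} it then matches the determinants for the lattice
$Q\oplus X^W$ up to a unit. These are also the determinants for $Q$.
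\end{proof}

\section{Recovering the parameters}\label{sec:rank2}

In this section we work out what a triangular isomorphism says about the
parameters in rank two, and we deduce Theorems \ref{A} and \ref{B}. In the
first three lemmas $X=Q$, and $\varphi$ is a triangular isomorphism. For a
parameter $q$ we write
\[
\kappa=q+2+q^{-1}=\frac{4}{1-\xi^2}\neq0.
\]
Note that $\xi'^2=\xi^2$ is equivalent to $q'=q^{\pm1}$.

\begin{lemma}\label{lem:A2}
In type $A_2$ we have $\xi'^2=\xi^2$.
\end{lemma}

\begin{proof}
Write the roots as $t_i/t_j$ with $t_1t_2t_3=1$, and let $e_1,e_2$ be the
elementary symmetric functions in the $t_i$. Then $Z$ is generated by
$r=e_1e_2$, $g_1=e_1^3$ and $g_2=e_2^3$, subject to $g_1g_2=r^3$. Expanding the
product gives
\begin{equation}\label{eq:A2}
f=r^2-\kappa(g_1+g_2)+(\kappa-1)(\kappa+2)\,r-(\kappa-1)^3.
\end{equation}
Let $c_1,c_2$ be the values of the symbol on the simple roots. By
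\eqref{eq:tri}, $\varphi(r)$ is a combination of $r$ and $1$, and
$\varphi(g_i)$ is a combination of $g_i$, $r$ and $1$. The constant terms
vanish, because $\varphi$ fixes the singular point of $\Spec Z$. The relation
$g_1g_2=r^3$ then gives
\[
\varphi(r)=c_1c_2\,r,\qquad\varphi(g_1)=c_1^2c_2\,g_1,\qquad
\varphi(g_2)=c_1c_2^2\,g_2.
\]
Compare coefficients in $\varphi(f)=(c_1c_2)^2f'$. Those of $g_1$ and $g_2$
give $c_1=c_2=\kappa/\kappa'$. The other two show that the numbers
\[
\frac{(\kappa-1)(\kappa+2)}{\kappa^2}=\frac{9-\xi^4}{8},\qquad
\frac{(\kappa-1)^3}{\kappa^4}=\frac{27-18\xi^4-8\xi^6-\xi^8}{256}
\]
are the same for $q$ and $q'$. Hence so are $\xi^4$ and $\xi^6$, and therefore
$\xi^2$.
\end{proof}

\begin{lemma}\label{lem:B2}
In type $B_2$, let $q_1$ be the parameter of the long roots, and let
$q_2=q_\beta$ and $q_0=q^*_\beta$ for a short root $\beta$. Then the unordered
pair $\{(\xi_0\xi_1)^2,(\xi_1\xi_2)^2\}$ is the same for $q$ and $q'$.
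\end{lemma}

\begin{proof}
Let $p$ and $r$ be the sum and the product of the two elements $x_\beta$ with
$\beta$ short and positive. Then $Z=\CC[p,r]$. With $\kappa=\kappa_1$,
$a=a_\beta$ and $b=b_\beta$ we have
\[
f=\bigl(p^2-\kappa r+\kappa(\kappa-4)\bigr)\,(r-ap+a^2)\,(r-bp+b^2).
\]
By \eqref{eq:tri}, $\varphi$ is an affine transformation, and $\varphi(p)$ does
not involve $r$. So $\varphi$ matches the parabolas and the pairs of lines. The
function $p$ is a coordinate on the parabola. The restriction of
$\kappa(r-ap+a^2)$ to the parabola is
\[
\bigl(p-\tfrac12\kappa a\bigr)^2-\tfrac14\kappa(\kappa-4)(a^2-4),
\]
and similarly for $b$. Divide the two terms
$\frac14\kappa(\kappa-4)(a^2-4)$ and $\frac14\kappa(\kappa-4)(b^2-4)$ by the
square of the difference $\frac12\kappa(a-b)$ of the two centres. The resulting
unordered pair is invariant under affine changes of $p$. By \eqref{eq:a-b} it
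consists of
\[
\xi_1^2\,\frac{a^2-4}{(a-b)^2}=\tfrac14\xi_1^2(\xi_2+\xi_0)^2
\qquad\text{and}\qquad
\xi_1^2\,\frac{b^2-4}{(a-b)^2}=\tfrac14\xi_1^2(\xi_2-\xi_0)^2.
\]
This pair determines the sum and the product of $(\xi_0\xi_1)^2$ and
$(\xi_1\xi_2)^2$.
\end{proof}

In type $G_2$, let $\alpha$ be the long and $\beta$ the short simple root. Put
$\xi=\xi_{s_\alpha}$, $\eta=\xi_{s_\beta}$ and
\[
x=\tfrac14(1-\xi^2),\qquad y=\tfrac14(1-\eta^2),\qquad d=3\xi^2y^2,\qquad
\tau_\pm=1-y\pm\xi\eta.
\]
Note that $xy\neq0$, so that $y$ and $d$ determine $\xi^2$ and $\eta^2$. Let
$\Sigma$ be the multiset
\[
\Sigma=\{\tau_+,\ \tau_-,\ y+2\sqrt{xy},\ y-2\sqrt{xy}\}.
\]

\begin{lemma}\label{lem:G2}
In type $G_2$ we have $d=d'$ and $\Sigma=\Sigma'$. If one of the conditions
{\rm(G1)--(G3)} holds, then also $y=y'$.
\end{lemma}

\begin{proof}
Write the short roots as $t_i^{\pm1}$ and the long roots as $t_i/t_j$, with
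$t_1t_2t_3=1$, $\theta_\alpha=t_1/t_2$ and $\theta_\beta=t_2$. Then
$Z=\CC[p,r]$ with $p=e_1+e_2$ and $r=e_1e_2$. Again $\varphi$ is affine, and
$\varphi(p)$ does not involve $r$. Let $\kappa=1/x$ and
$\rho=r+\frac32\kappa p+\frac12(\kappa-1)(\kappa+2)$. By \eqref{eq:A2}, the
long roots contribute to $f$ the factor
\[
\rho^2-\kappa\,(p+\kappa-1)^2\,(p+2+\tfrac14\kappa).
\]
The short roots contribute $p^2-r/y$ plus a polynomial of degree at most one in
$p$. In the coordinates $U=4xy^2(p+\kappa-1)$ and $V=8x^2y^3\rho$, these two
irreducible factors are multiples of
\begin{equation}\label{eq:normal}
V^2-U^2(U-d)\qquad\text{and}\qquad U^2-2V+lU+n,
\end{equation}
for some constants $l$ and $n$. The map $\varphi$ matches the singular points
of the cubics, and neither cubic has a term $UV$. So $\varphi(U)=aU'$ and
$\varphi(V)=bV'$ with $a,b\in\CC^\times$. By \eqref{eq:normal}, $b^2=a^3$ and
$b=a^2$. Hence $a=b=1$, and $d,l,n$ are the same for $q$ and $q'$.

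The cubic is parametrised by $U=\tau^2+d$, $V=\tau U$. The point
$(q_\alpha^{1/2}z,\,q_\alpha^{-1/2}z,\,z^{-2})$ of $T$ maps to the point with
\begin{equation}\label{eq:tau}
\tau=y\Bigl(1+2\,\frac{z+z^{-1}}{q_\alpha^{1/2}+q_\alpha^{-1/2}}\Bigr).
\end{equation}
The factor of the short roots restricts to a polynomial of degree four in
$\tau$. Its zeros come from $z=q_\beta^{\pm1}q_\alpha^{1/2}$ and
$z=\pm q_\beta^{1/2}$. By \eqref{eq:tau} they are $\tau_\pm$ and
$y\pm2\sqrt{xy}$. Thus $\Sigma=\Sigma'$.

In case (G3), say $q'=1$, we have $d=0$ and
$\Sigma=\{\frac34,\frac34,\frac34,-\frac14\}$. So $\xi=0$, and $1-y$ is a
repeated member of $\Sigma$. Hence $y=\frac14=y'$.

In case (G2), $\Sigma=\{3y,3y,-y,2-5y\}$. If $y\neq y'$, then $3y'$ is a second
repeated member, which forces $y=\frac12$. By symmetry $y'=\frac12$, a
contradiction.

In case (G1), the numbers $x,y,x',y'$ lie in $(0,\frac14]$. Suppose $y'<y$. The
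members of $\Sigma$ have sum $2$, while the pairs $y\pm2\sqrt{xy}$ and
$y'\pm2\sqrt{x'y'}$ have sums at most $\frac12$. So these pairs have a common
member $k$. Then $\xi^2y=y-(k-y)^2$ and $d/3=y^2-y(k-y)^2$, and the same holds
with dashes. Dividing $d-d'=0$ by $3(y-y')$ gives
\[
0=\xi^2y+\xi'^2y'+k^2-yy'>\xi^2y+k^2-y^2=y(1-2y+2k).
\]
But $k\geq y-\sqrt y$, so the right hand side is at least
$y(1-2\sqrt y)\geq0$. This is a contradiction.
\end{proof}

\begin{remark}\label{rem:G2}
Since $2y'$ is a sum of two members of $\Sigma$, there are always at most six
possibilities for $(\xi'^2,\eta'^2)$. The invariants $d$ and $\Sigma$ do not
always determine $y$. For instance, they agree when $y'=1-y$,
$\xi^2=(1-y)^2/(5y^2-5y+1)$ and $\xi'^2=y^2/(5y^2-5y+1)$. We do not decide
whether such algebras are derived equivalent.
\end{remark}

An isomorphism also preserves the dimensions of modules. This removes the
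ambiguity.

\begin{lemma}\label{lem:G2iso}
In type $G_2$, suppose that the triangular isomorphism $\varphi$ is induced by
a Morita equivalence which preserves dimensions. Then $y=y'$.
\end{lemma}

\begin{proof}
We identify the two centres by the coordinates $U,V$. By \eqref{eq:bernstein},
the four one-dimensional modules have weights $t\in T$ with
$\theta_\alpha(t)=q_\alpha^{\pm1}$ and $\theta_\beta(t)=q_\beta^{\pm1}$. As
$-1\in W$, their central characters are the points of the cubic with parameters
$\tau_+$ and $\tau_-$. So this set of points is the same for $q$ and $q'$. It
suffices to prove $\{\tau_+,\tau_-\}=\{\tau'_+,\tau'_-\}$, because
$\tau_++\tau_-=2-2y$. A point of the cubic determines its parameter, unless
$d\neq0$ and the point is the node $\tau^2=-d$. So assume $d\neq0$. Two cases
remain.

Suppose that both points are the node. Then $\tau_+=\pm\tau_-$, so
$y\in\{\frac14,1\}$, and likewise for $y'$. Assume $y=\frac14$ and $y'=1$. Then
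$d=-\frac9{16}$, $x=1$ and $4x'y'=\frac{19}{16}$. So $\Sigma$ consists of
rational numbers and $\Sigma'$ does not, which is impossible. Hence $y=y'$.

Suppose that exactly one of the two points is the node. Let $\chi$ be a
one-dimensional module with this central character, and let $t$ be its weight.
The node is the orbit of $(jq_\alpha,j,jq_\alpha^{-1})$, where $j$ is a
primitive cube root of unity. Stabilisers in $T$ are generated by reflections,
and $q_\alpha\neq\pm1$. So if $t$ has a non-trivial stabiliser, then
$q_\alpha=j^{\pm1}$ and $q_\beta^3=1$. In that case both points are the orbit
of $(1,j,j^2)$, which we have excluded. Thus $t$ has trivial stabiliser, and
the same holds for $q'$.

We now describe the completion $\widehat H$ of $H$ at the node, as in Rodier's
analysis of regular principal series \cite{Rod}. The ring $A$ becomes a product
of copies of $\widehat Z$, with idempotents $e_w$ belonging to the points $wt$,
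and all $D_\gamma$ become units. So $\widehat H$ is the subalgebra of
$M_{12}(\widehat Z)$ generated by the $e_w$, by $N_\alpha s_\alpha$ and by
$N_\beta s_\beta$. The $e_w$ are primitive, and $\widehat He_1$ is the
projective cover of $\chi$. A gallery from $1$ to $w$ and back crosses each
wall $\gamma$ with $\gamma>0>w\gamma$ in both directions, and a minimal one has
no further crossings. By \eqref{eq:ratio},
\[
e_1\widehat He_w\widehat He_1
=\Bigl(\prod_{\gamma>0>w\gamma}f_\gamma\Bigr)\widehat Ze_1.
\]
The collection of these ideals of $\widehat Z$ is attached to $\chi$ in a
Morita invariant way. Its maximal proper members are $(f_\alpha)$ and
$(f_\beta)$. The second defines the parabola. The first defines the branch of
the cubic through the parameter $\tau_\pm$ belonging to $\chi$. So this
parameter is preserved too, and $\{\tau_+,\tau_-\}=\{\tau'_+,\tau'_-\}$.
\end{proof}

\begin{theorem}[Theorems \ref{A} and \ref{B}]\label{thm:main}
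Let $H=H(\cR,q)$ and $H'=H(\cR',q')$, where no parameter equals $-1$.
\begin{enumerate}
\item If $(\cR,q)$ and $(\cR',q')$ are similar, then $H\cong H'$.
\item If $H$ and $H'$ are derived equivalent, then $\cR\cong\cR'$. If moreover
  one of {\rm(G1)--(G3)} holds on each component of type $G_2$, then $(\cR,q)$
  and $(\cR',q')$ are similar.
\item If $H\cong H'$, then $(\cR,q)$ and $(\cR',q')$ are similar.
\end{enumerate}
In {\rm(2)}, components are matched by the identification of Proposition
\ref{prop:datum}.
\end{theorem}

\begin{proof}
(1) Define $\sigma_s$ by $T_s=\frac12(q_s+1)(\sigma_s+\xi_s)$. These generators
are familiar from the right-angled case, see \cite{CKLa}. The algebra $H$ is
generated by $\Omega$ and the $\sigma_s$. The relations say that $\Omega$
permutes the $\sigma_s$, that $\sigma_s^2=1$, and that the elements
$\sigma_s+\xi_s$ satisfy the braid relations. Inverting $q$ on a conjugacy
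class changes the sign of $\xi_s$ there, and this is compensated by
$\sigma_s\mapsto-\sigma_s$.

For $m_{st}=2$ or $\infty$ the parameters do not enter the relations. For
$m_{st}=4$, the commutator $\sigma_s\sigma_t-\sigma_t\sigma_s$ anticommutes
with $\sigma_s$ and with $\sigma_t$, so the braid relation becomes
\begin{equation}\label{eq:m4}
(\sigma_s\sigma_t)^2-(\sigma_t\sigma_s)^2
+2\xi_s\xi_t\,(\sigma_s\sigma_t-\sigma_t\sigma_s)=0.
\end{equation}
Hence under (S1) and (S2) the presentations of $H$ and $H'$ coincide.

(2) By Corollary \ref{cor:invariant} and Proposition \ref{prop:datum}, we may
assume that $\cR=\cR'$ and that there is a triangular isomorphism. By Lemma
\ref{lem:restrict}, Lemmas \ref{lem:A2}--\ref{lem:G2} apply to each pair of
adjacent simple roots. We verify (S1) and (S2) for each irreducible component
of $R$.

For type $A_1$ there is nothing to prove. For the other simply laced types and
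for $F_4$, each conjugacy class in $S$ contains a simple reflection lying in a
subdiagram of $\Pi$ of type $A_2$. So $q'=q$ after inversions, by Lemma
\ref{lem:A2}. For $G_2$ the same follows from Lemma \ref{lem:G2}.

Let the component have type $C_n$ with $n\geq3$. Its Coxeter graph has type
$\widetilde B_n$, with conjugacy classes $\{s_0,\dots,s_{n-1}\}$ and $\{s_n\}$,
and $s_n$ lies only on the edge with label $4$. Lemma \ref{lem:A2} gives (S1)
after an inversion on the first class. By Lemma \ref{lem:B2},
$\xi_{n-1}\xi_n=\pm\xi'_{n-1}\xi'_n$. The sign is corrected by an inversion at
$s_n$.

Let the component have type $B_n$ with $n\geq2$. Its Coxeter graph has type
$\widetilde C_n$, with ends $s_0$ and $s_n$. Condition (S1) is empty for $n=2$,
and for $n\geq3$ it is arranged by Lemma \ref{lem:A2}. By Lemma \ref{lem:B2},
the products on the two edges with label $4$ agree for $q$ and $q'$ up to signs
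and up to order. If the short roots are not special, then $s_0$ and $s_n$ are
conjugate, the two products are equal, and one inversion corrects the sign. If
they are special, then $\Omega$ fixes this component, so the symmetry of the
graph extends to $(\tW,S,\Omega)$. It corrects the order, and inversions at
$s_0$ and $s_n$ correct the signs.

(3) Only components of type $G_2$ need a further argument. Such a component
splits off, so $X=X_1\oplus X_2$, $H=H_1\otimes H_2$ and $Z=Z_1\otimes Z_2$,
with $H_1$ of type $G_2$. Let $\varphi$ be the triangular isomorphism given by
$H\cong H'$. By \eqref{eq:tri} it preserves $Z_1$ and $Z_2$, and on $Z_1$ it is
the triangular isomorphism obtained from Lemma \ref{lem:restrict}. Reduce
modulo a general maximal ideal of $Z_2$. By Lemma \ref{lem:embed} this gives
$M_N(H_1)\cong M_N(H'_1)$, where $N$ is the order of the Weyl group of the
second factor. So $\varphi|_{Z_1}$ is induced by a Morita equivalence which
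preserves dimensions, and Lemma \ref{lem:G2iso} applies.
\end{proof}

\section{Examples and applications}

This section begins with an isomorphism between two algebras with different
equal parameters. We then prove Theorem \ref{C}, answer Iwahori's question, and
turn to groups over local fields.

\subsection{An explicit isomorphism}

Consider the Coxeter group of type $\widetilde C_2$, with generators
$s_0,s_1,s_2$ and $m_{01}=m_{12}=4$. Let $H$ and $H'$ be its Hecke algebras
with equal parameters
\[
q=3\qquad\text{and}\qquad q'=\frac{3+4i}{5}.
\]
Then $\xi=\frac12$ and $\xi'=\frac i2$. So the coefficient $2\xi_s\xi_t$ in
\eqref{eq:m4} is $\frac12$ for $H$ and $-\frac12$ for $H'$. Therefore
\[
\sigma_{s_0}\mapsto\sigma'_{s_0},\qquad
\sigma_{s_1}\mapsto-\sigma'_{s_1},\qquad
\sigma_{s_2}\mapsto\sigma'_{s_2}
\]
defines an isomorphism $H\to H'$. Thus the Iwahori--Hecke algebra of
$Sp_4(\QQ_3)$ is also an equal parameter algebra with a parameter of absolute
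value one.

\subsection{Equal parameters and group algebras}

Here roots in $2X$ are allowed. The replacement described in Section
\ref{sec:det} introduces generators with parameter $1$. Each of them lies only
on one edge, with label $4$ or $\infty$.

\begin{theorem}[Theorem \ref{C}]\label{thm:equal}
Let $\cR$ have a component of rank at least two, and let $q,q'\in\CC^\times$.
The following are equivalent.
\begin{enumerate}
\item[(a)] $H_q$ and $H_{q'}$ are isomorphic.
\item[(b)] $H_q$ and $H_{q'}$ are Morita equivalent.
\item[(c)] $H_q$ and $H_{q'}$ are derived equivalent.
\item[(d)] $q'=q^{\pm1}$, or all components have type $A_1$ or $B_2$,
  $q,q'\neq-1$ and $\xi'^2=-\xi^2$.
\end{enumerate}
\end{theorem}

\begin{proof}
Clearly (a) implies (b), and (b) implies (c). Assume (c). If one of $q,q'$ is
$-1$, then so is the other, by Corollary \ref{cor:invariant}. Otherwise the
data are similar, by Theorem \ref{thm:main}(2) with (G2). If there is an edge
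with label $3$ or $6$, then $q'=q^{\pm1}$ by (S1). If not, all components have
type $A_1$ or $B_2$. The product on an edge with label $4$ is then $\xi^2$ or
$0$, and $\xi^2$ occurs. So (S2) gives $\xi'^2=\pm\xi^2$. This proves (d).

Assume (d), with $q\neq-1$. Then the data are similar. In the exceptional case,
one inverts $q'$ at the middle vertex of each graph $\widetilde C_2$. So (a)
follows from Theorem \ref{thm:main}(1).
\end{proof}

For arbitrary parameters we return to the convention that no root lies in $2X$.

\begin{corollary}\label{cor:Iwahori}
The algebra $H(\cR,q)$ is derived equivalent to $\CC[\tW]$ if and only if it is
isomorphic to $\CC[\tW]$. This happens precisely when no parameter equals $-1$,
both ends of each edge with label $3$ or $6$ have parameter $1$, and at least
one end of each edge with label $4$ has parameter $1$.
\end{corollary}

\begin{proof}
Apply Corollary \ref{cor:invariant}, and Theorem \ref{thm:main} with $q'=1$.
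Condition (G3) holds.
\end{proof}

\subsection{General linear groups over local fields}

Let $F$ be a non-archimedean local field whose residue field has $q_F$
elements. The category of smooth complex representations of $GL_n(F)$ is the
product of its Bernstein blocks. A block is given by distinct inertial classes
$\pi_1,\dots,\pi_k$ of supercuspidal representations of groups $GL_{m_i}(F)$,
and multiplicities $e_i\geq1$ with $\sum e_im_i=n$. By Bushnell and Kutzko
\cite{BK1,BK2}, it is the module category of
\begin{equation}\label{eq:block}
\bigotimes_{i=1}^kH\bigl(GL_{e_i},\,q_F^{\,d_i}\bigr).
\end{equation}
Here $d_i=m_i/e(E_i|F)$, where $E_i$ is the field attached to a simple type
contained in $\pi_i$.

\begin{theorem}[Theorem \ref{D}]\label{thm:padic}
For $n\geq3$, the categories of smooth complex representations of $GL_n(F)$ and
$GL_n(F')$ are equivalent if and only if $q_F=q_{F'}$.
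\end{theorem}

\begin{proof}
The blocks are indecomposable, so an equivalence matches them. Hence
$H(GL_n,q_F)$ is Morita equivalent to one of the algebras \eqref{eq:block} for
$F'$. By Theorem \ref{thm:main}(2) the root data are isomorphic. So $k=1$,
$e_1=n$ and $m_1=d_1=1$. Theorem \ref{thm:equal} now gives $q_F=q_{F'}$.

Conversely, let $q_F=q_{F'}$. Every divisor $d$ of $m$ occurs for some
supercuspidal representation of $GL_m(F)$. For $d=m$ one takes level zero. For
$d<m$ one takes a simple type defined by the inverse of a uniformiser in a
totally ramified extension of degree $m/d$, see \cite{BK1}. Twisting by
characters gives infinitely many inertial classes with the same $m$ and $d$,
and there are only countably many inertial classes altogether. So over either
field, each multiset of triples $(e_i,m_i,d_i)$ with $d_i\mid m_i$ and
$\sum e_im_i=n$ belongs to a countably infinite set of blocks. By
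\eqref{eq:block}, the two categories are equivalent.
\end{proof}

\end{document}
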